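\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PB}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\FPdim}{\mathrm{FPdim}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\tr}{\mathrm{tr}}
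\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title[Property F for multiplicity-free categories]
{A three-strand criterion and the property F conjecture for multiplicity-free categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the braid group representations of a braided fusion category are all
unitarizable, or all have finite image, as soon as this is true on three strands.
The proof compares the Hodge structure on a space of conformal blocks with its mirror
image. We deduce that a weakly integral category with multiplicity-free generators has
finite braid group images. This completes the proof of the property F conjecture for
multiplicity-free modular categories.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{NR}, D.~Naidu and E.~Rowell conjectured that the following equivalence holds
for every braided fusion category $\CC$:
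\begin{equation}\label{conj}
\begin{gathered}
\text{$\B_n$ has finite image in $\End(X^{\otimes n})$ for all $X$ and $n$}\\
\Longleftrightarrow\quad \FPdim(\CC)\in\Z .
\end{gathered}
\end{equation}
The first condition is called \emph{property F} and the second \emph{weak integrality}.
The evidence came from determinations of closed braid group images, one family at a
time \cite{J,FLW,LRW,LR}. For instance, Larsen and Rowell \cite{LR} identify the BMW
algebras at $r=q^3$ with symmetric squares of Temperley-Lieb algebras. They find that
the images are all finite exactly when $q^2$ has order $6$, which is the one weakly
integral case in their family.

That property F implies weak integrality was recently proved for modular categories in
\cite{LiR} and \cite{ABCPT}, and for pseudo-unitary categories in \cite{LiR}. The opposite
implication is known for weakly group-theoretical categories, by work of Green and
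Nikshych \cite{GN} which extends \cite{ERW} and \cite{RW}. Their proof starts from a
construction of the category out of finite groups, and it is not known whether every
weakly integral category can be so constructed.

We prove this implication under a hypothesis on the fusion rules alone: that $\CC$ is
generated by simple objects $a$ such that $a\otimes b$ has no repeated summand for any
simple $b$. Thus (\ref{conj}) is true for all multiplicity-free modular categories.
Under the same hypothesis, we show that positivity of the dimensions is enough to make
every braid group representation unitarizable. These results are Theorem~\ref{main}.

We do not prove (\ref{conj}) for arbitrary fusion rules. What we prove in general
(Theorems~\ref{criterion} and \ref{finite}) is that both finiteness and unitarizability
are decided by $\B_3$. For a weakly integral category, property F even follows if the
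invariants of colored two-bridge links take only finitely many values. It is essential
here to let the object vary. When $q^2$ has order $10$, the generating object in
\cite{LR} gives a finite image of $\B_3$ and an infinite image of $\B_4$.

The main tool is the Hodge structure on conformal blocks, constructed by Godfard
\cite{G1,G2} following work of Deroin and March\'e \cite{DM}. We follow one vector,
the coevaluation of $a\otimes b$, between two degenerations of a four-punctured sphere.
At the first it has a single Hodge degree. At the second it has a component in degree
$2p$, up to a shift, for every Hodge degree $p$ occurring in the multiplicity spaces of
$a\otimes b$. If its orbit is bounded the two descriptions must agree, and this forces
all Hodge structures to be trivial. To pass from unitarity to finiteness we argue at
all places of a number field, as in \cite{BH}. At the finite places we use harmonic
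maps to buildings \cite{GS}.

\section{Categorical Notation and Results}\label{cat}

Throughout, $\CC$ is a braided fusion category over $\C$, which we take to be strict;
our general reference is \cite{EGNO}. The letters $a,b,c$ denote simple objects, and sums
over them run over isomorphism classes. A set $\G$ of simple objects \emph{generates}
$\CC$ if every simple object is a summand of a tensor product of members of $\G$.

A finite dimensional complex representation of a group is unitarizable if and only if
its image is bounded. We say that $\CC$ has \emph{property U} if the braid group $\B_n$
has bounded image in $\End(X^{\otimes n})$ for all objects $X$ and all $n$.

For a sequence $\ba=(a_1,\ldots,a_n)$ we set
$$V(\ba;c):=\Hom(c,a_1\otimes\cdots\otimes a_n).$$
The pure braid group $\PB_n$ acts on this space. We regard it as a local system on the
space $\Conf_n$ of $n$-tuples of distinct complex numbers, trivialized over the
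\emph{chamber} of real configurations $z_1<\cdots<z_n$.

When $\CC$ is ribbon, we write $d_a$ for the dimensions, $\theta_a$ for the twists,
$\Tr$ for the categorical trace, and $J(L)$ for the Reshetikhin-Turaev invariant of a
colored framed oriented link $L$. Ordinary traces are written $\tr$.

We collect the standard facts that we need. Part (b) is from \cite{Mu,BK}, and the
others are from \cite{ENO}. Part (e) is the vanishing of the second Davydov-Yetter
cohomology group.

\begin{prop}\label{standard}
\begin{enumerate}
\item[(a)] There is a ribbon fusion category $\tilde\CC$, the sphericalization, with a
faithful and essentially surjective braided tensor functor $\tilde\CC\to\CC$.
\item[(b)] If $\CC$ is ribbon, it is a full ribbon subcategory of its Drinfeld center
$\M$, which is modular. In $\M$ the dimensions are real and non-zero, and the twists are
roots of unity. The functions $\chi_c(y):=S_{y,c}/d_c$ on the simple objects of $\M$ are
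linearly independent, and $\chi_c(y^*)=\overline{\chi_c(y)}$.
\item[(c)] A weakly integral category is pseudo-unitary. A pseudo-unitary braided fusion
category has a ribbon structure with all $d_a>0$.
\item[(d)] The category $\CC$ is defined over a number field.
\item[(e)] Let $k_{X,Y}\in\End(X\otimes Y)$ be natural in $X$ and $Y$, and suppose that
$$k_{X,Y}\otimes 1+k_{X\otimes Y,Z}=1\otimes k_{Y,Z}+k_{X,Y\otimes Z}.$$
Then there is a function $\varphi$ on the simple objects such that $k_{a,b}$ acts on
$V(a,b;c)$ as the scalar $\varphi(a)+\varphi(b)-\varphi(c)$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{reduce}
\begin{enumerate}
\item[(a)] Suppose $\G$ generates $\CC$. If $\PB_n$ has bounded (resp.\ finite) image on
$V(\ba;c)$ for all $n$, all $\ba\in\G^n$ and all $c$, then $\CC$ has property U
(resp.\ F).
\item[(b)] If $\CC$ is ribbon, the images of $\PB_3$ and $\PB_4$ on
$V(a_1,a_2,a_3,a_4;\one)$ agree up to a finite group of scalars.
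\end{enumerate}
\end{lemma}

\begin{proof}
Any object $X$ is a summand of a direct sum of tensor products of members of $\G$. So the
action of $\PB_n$ on $X^{\otimes n}$ is a summand of a finite sum of actions obtained by
cabling from those in (a). Since $\PB_n$ has finite index in $\B_n$, this proves (a).

On $\Hom(\one,X\otimes Y)$ the operators $\theta_X\otimes 1$ and $1\otimes\theta_Y$ agree.
Hence, on the space in (b),
$$\sigma_3^2=\theta_{a_1}\theta_{a_2}\theta_{a_3}^{-1}\theta_{a_4}^{-1}\,\sigma_1^2.$$
The same holds for any ordering of $a_1,a_2,a_3$. As $\PB_4$ is generated by $\PB_3$ and
the $\B_3$-conjugates of $\sigma_3^2$, (b) follows.
\end{proof}

The next lemma is needed for Theorem~\ref{integral}. It is an elementary form of the
principle that the space of finite subsets of a curve carries no non-constant
functions \cite{BD}.

\begin{lemma}\label{ran}
Fix $d\ge1$. For each $n\ge 1$ let $f_n\in\C[z_1,\ldots,z_n]$ be symmetric and homogeneous
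of degree $d$, and suppose that for $n\ge2$
$$f_n(z_2,z_2,z_3,\ldots,z_n)=f_{n-1}(z_2,z_3,\ldots,z_n).$$
Then every $f_n$ is zero.
\end{lemma}

\begin{proof}
Fix $x_1,\ldots,x_j\in\C$, put $x_0=0$, and take $n\ge j+1+d$. For non-negative integers
$m=(m_0,\ldots,m_j)$ with sum $n$, let $P(m)$ be the value of $f_n$ at the point in which
$x_i$ is repeated $m_i$ times. Since $f_n$ is a polynomial in the power sums, $P$ is
given by a polynomial in $m$ of degree at most $d$.

If all $m_i\ge1$, then $P(m)=f_{j+1}(x_0,\ldots,x_j)$. These $m$ are the lattice points of
a simplex of side at least $d$, so $P$ is constant. Its value at $(n,0,\ldots,0)$ is $0$.
Its value when $m_0=0$ and the other $m_i$ are positive is $f_j(x_1,\ldots,x_j)$.
\end{proof}

\section{Hodge Gradings}

In this section $\CC$ is ribbon.

\subsection{Definitions and Known Results}

\begin{defn}
Let $V$ be a complex local system on a smooth connected quasi-projective variety. A
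\emph{Hodge grading} of $V$ is a smooth endomorphism $H$ of the associated flat bundle,
diagonalizable with constant rational eigenvalues, whose eigenbundles $V^p$ satisfy:
\begin{enumerate}
\item[(H1)] the flat connection maps sections of $V^p$ into
$$A^{1,0}(V^{p-1})\oplus A^1(V^p)\oplus A^{0,1}(V^{p+1});$$
\item[(H2)] for some flat Hermitian form the $V^p$ are mutually orthogonal and definite,
with opposite signs on $V^p$ and $V^{p+1}$.
\end{enumerate}
\end{defn}

In other words, $V$ is a direct sum of polarizable complex variations of Hodge structure,
with degrees shifted by rational numbers. The dual local system has the Hodge grading
$-H^T$. If $\iota$ is an antiholomorphic automorphism of the base, then $-\iota^*H$ is a
Hodge grading of $\iota^*V$.

\begin{prop}[{\cite[\S1]{De}}]\label{deligne}
If $V$ has a Hodge grading $H$, then
\begin{equation}\label{isotypic}
V=\bigoplus_i S_i\otimes W_i,\qquad H=\bigoplus_i\,(H_i\otimes 1+1\otimes K_i).
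\end{equation}
Here the $S_i$ are pairwise non-isomorphic irreducible local systems, the $W_i$ are vector
spaces, $K_i\in\End(W_i)$, and $H_i$ is a Hodge grading of $S_i$. A Hodge grading of an
irreducible local system is unique up to adding a constant.
\end{prop}

It follows that two Hodge gradings of $V$ differ by a flat endomorphism. It also follows
that $H_i$ is a scalar whenever $S_i$ has bounded monodromy, since $0$ is then a Hodge
grading of $S_i$.

Suppose we are given $h_{a,b}\in\End(a\otimes b)$ for all simple $a$ and $b$. These extend
uniquely to a natural endomorphism $h_{X,Y}$ of the tensor product. For a bracketing $t$
of $a_1\otimes\cdots\otimes a_n$, let $h_t$ be the sum of the operators
$1\otimes h_{X,Y}\otimes 1$ over the $n-1$ products $X\otimes Y$ formed in $t$. For example,
$$h_{(ab)c}=h_{a,b}\otimes 1+h_{a\otimes b,c}.$$
We write $z\to t$ when $z$ tends, within the chamber, to the maximally degenerate stable
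curve whose dual tree is $t$.

\begin{theorem}[Godfard \cite{G1,G2}]\label{godfard}
There are diagonalizable operators $h_{a,b}\in\End(a\otimes b)$, with rational eigenvalues,
such that every $V(\ba;c)$ has a Hodge grading $H$ satisfying
$$\lim_{z\to t}H(z)=h_t\quad\text{for every bracketing $t$.}$$
In particular, $V(\ba;c)$ is semisimple.
\end{theorem}

This is stated in \cite{G1} in terms of modular functors: the conformal blocks carry
complex variations of Hodge structure, over the orbifold compactifications of the moduli
spaces, which are respected by the gluing isomorphisms. The semisimplicity assumed there
is proved in \cite{G2}. We apply it in genus zero to the center $\M$ of $\CC$. The operator
$h_{a,b}$ is the grading of the three-point blocks, and the limit formula is the
compatibility with gluing. We fix the operators $h_{a,b}$ from now on.

\subsection{Mirror Images}

For a colored framed oriented tangle $T$, let $\bar T$ be its reflection in a horizontal
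plane, with all orientations reversed.

\begin{lemma}\label{linkconj}
For every link $L$ colored by simple objects of $\M$, we have $J(\bar L)=\overline{J(L)}$.
\end{lemma}

\begin{proof}
As twists are roots of unity, we may change the framing and assume that $L$ is the closure
of a braid $\beta$ whose strands are colored by $\ba$. Then $\bar L$ is the closure of
$\beta^{-1}$, and
$$J(L)=\sum_c d_c\,\tr\bigl(\beta\mid V(\ba;c)\bigr).$$
The braid $\beta$ lies in the group $\Gamma\supset\PB_n$ of braids preserving $\ba$. The
$\Gamma$-module $V(\ba;c)$ is a summand of the module induced from its restriction to
$\PB_n$. The induced module is a direct image under a finite covering, so it has a Hodge
grading, by Theorem~\ref{godfard} for $\M$. By Proposition~\ref{deligne}, each of its
irreducible summands preserves a non-degenerate Hermitian form. Therefore
$\tr(\beta^{-1})=\overline{\tr(\beta)}$ on $V(\ba;c)$. The $d_c$ are real, and the lemma
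follows.
\end{proof}

Define $h'_{a,b}\in\End(a\otimes b)$ by requiring that its dual morphism be $h_{b^*,a^*}$.

\begin{lemma}\label{mirror}
There is a real-valued function $\varphi$ on the simple objects such that
$h'_{a,b}-h_{a,b}$ acts on $V(a,b;c)$ as $\varphi(a)+\varphi(b)-\varphi(c)$.
\end{lemma}

\begin{proof}
Let $A=a_1\otimes\cdots\otimes a_n$, and put $V=\Hom(c,A)$ and
$$V'=\Hom(c^*,A^*)=V(a_n^*,\ldots,a_1^*;c^*).$$
Let $H$ and $H'$ be their Hodge gradings. Duality identifies $V'$ with $\Hom(A,c)$, which is
the dual space of $V$. For $f\in\End(A)$, the action of $f^*$ on $V'$ is then the transpose
of the action of $f$ on $V$.

The dual of the braiding of $X$ with $Y$ is the braiding of $X^*$ with $Y^*$. So the dual of
a pure braid $\beta$ is the braid $\beta^\flat$ obtained by reading $\beta$ backwards and
replacing $\sigma_i$ by $\sigma_{n-i}$. The antiholomorphic involution
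$$\iota(z_1,\ldots,z_n)=(-\bar z_n,\ldots,-\bar z_1)$$
preserves the chamber and sends $\sigma_i$ to $\sigma_{n-i}^{-1}$, hence $\beta$ to
$(\beta^\flat)^{-1}$. Thus $V$ is the pullback under $\iota$ of the dual of $V'$.

Dualizing and pulling back each change the sign of a Hodge grading. So $H'(\iota z)^T$ is a
second Hodge grading of $V$, and $H'(\iota z)^T-H(z)$ is constant on the chamber. As $z\to t$,
the point $\iota z$ tends to the mirror image of $t$, and this difference tends to
$h'_t-h_t$. Hence $h'_t-h_t$ does not depend on $t$.

For $n=3$ this says that $h'-h$ satisfies the hypothesis of Proposition~\ref{standard}(e),
which provides $\varphi$. Since $h$ and $h'$ have real eigenvalues, we may replace $\varphi$
by its real part.
\end{proof}

\section{Harmonic Norms}

Let $K$ be a finite extension of $\mathbb{Q}_p$. We use the following consequence of the
theory of harmonic maps to buildings \cite{GS,Ey}; see also \cite{BBT}.

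\begin{prop}\label{forms}
To each semisimple $K$-local system $V$ of rank $N$ on a smooth connected complex projective
variety $Y$ one can attach holomorphic symmetric differentials
$s_k(V)\in H^0(Y,\mathrm{Sym}^k\Omega^1_Y)$, $k\ge1$, such that:
\begin{enumerate}
\item[(a)] at each point there are cotangent vectors $\alpha_1,\ldots,\alpha_N$ with
$s_k(V)=\sum_i\alpha_i^k$ for all $k$;
\item[(b)] $s_k(V\oplus V')=s_k(V)+s_k(V')$;
\item[(c)] $s_k(f^*V)=f^*s_k(V)$ for every morphism $f\colon Y'\to Y$ of such varieties;
\item[(d)] if all $s_k(V)$ vanish, then the monodromy of $V$ is bounded in $\GL_N(K)$.
\end{enumerate}
\end{prop}

We recall where this comes from. There is an equivariant, locally Lipschitz, pluriharmonic
map $u$ from the universal cover of $Y$ to the building of norms on $K^N$. Off a closed set
of Hausdorff codimension at least two, $u$ locally takes values in one apartment $\R^N$, and
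there $\alpha_i=\partial u_i$. The power sums are bounded and holomorphic, so they extend to
$Y$. Any two choices of $u$ are parallel and give the same power sums. This yields all the
assertions, except for (c) when $f$ maps into the singular set.

For that case, let $g$ be the restriction of $u$ to a small holomorphic disk, and approximate
the disk by generic translates. The vector-valued distance in the building satisfies the
triangle inequality for the dominance order. So the derivative of $g$ along a tangent vector
$\xi$ is dominated by $(2\,\mathrm{Re}\,\alpha_i(\xi))_i$. The energies of the approximating
harmonic maps converge to that of $g$ \cite{KS}. Hence these two vectors have the same length
almost everywhere, and so they agree up to order.

Proposition~\ref{forms} extends, with regular $s_k(V)$, to smooth quasi-projective $Y$,
provided that the local monodromies of $V$ at infinity have finite order. Indeed, by
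Selberg's lemma the monodromy group becomes torsion-free on a finite \'etale Galois cover
of $Y$. The local system then extends to a smooth projective compactification of the cover.
By (c), the differentials obtained there descend to $Y$, do not depend on the choices, and
again satisfy (a)--(d).

\begin{theorem}\label{integral}
Let $\CC$ be a ribbon fusion category defined over a number field $E$, and let $K$ be the
completion of $E$ at a finite place. Then $\PB_n$ has bounded image on each $V(\ba;c)$,
regarded as a vector space over $K$.
\end{theorem}

\begin{proof}
The local system $V(\ba;c)$ is semisimple by Theorem~\ref{godfard}. Its local monodromies at
infinity are products of commuting full twists on groups of strands, so they have finite
order. Fix $c$ and integers $k,m\ge1$. Put
$$\xi_m=\sum_i z_i^{m+1}\frac{\partial}{\partial z_i},\qquad
F_\ba=s_k\bigl(V(\ba;c)\bigr)(\xi_m).$$
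Then $F_\ba$ is a regular function on $\Conf_n$. Dilations preserve the isomorphism class of
the local system, so $F_\ba$ is homogeneous of degree $km$.

We examine $F_\ba$ near $z_1=z_2$. Choose $r\ge1$ such that $\sigma_1^{2r}$ acts trivially,
and substitute $z_1=z_2-s^r$. The pullback of $V(\ba;c)$ extends across the divisor $s=0$,
which is a copy of $\Conf_{n-1}$. Its restriction to this divisor is given by cabling, and is
$$\bigoplus_b V(b,a_3,\ldots,a_n;c)^{\oplus N_{a_1a_2}^b},
\qquad N_{a_1a_2}^b=\dim V(a_1,a_2;b).$$
In the coordinates $s,z_2,\ldots,z_n$ we have
$$\xi_m=\frac{z_1^{m+1}-z_2^{m+1}}{r(z_1-z_2)}\,s\frac{\partial}{\partial s}
+\sum_{i\ge2}z_i^{m+1}\frac{\partial}{\partial z_i}.$$
This vector field is regular and tangent to the divisor, where it restricts to the field
$\xi_m$ of $\Conf_{n-1}$. So $F_\ba$ has no pole along $z_1=z_2$, and by
Proposition~\ref{forms}(b) and (c),
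\begin{equation}\label{merge}
F_\ba(z_2,z_2,z_3,\ldots,z_n)=\sum_b N_{a_1a_2}^b\,F_{(b,a_3,\ldots,a_n)}(z_2,\ldots,z_n).
\end{equation}
Because of the braiding, $F_\ba(z)$ is unchanged when $\ba$ and $z$ are permuted together.
It therefore has no pole along any diagonal, and is a polynomial.

Now let $\mu(a)=\FPdim(a)/\FPdim(\CC)$, and set
$$f_n=\sum_{\ba}\mu(a_1)\cdots\mu(a_n)\,F_\ba .$$
This polynomial is symmetric. Since
$\sum_{a_1,a_2}\mu(a_1)\mu(a_2)N_{a_1a_2}^b=\mu(b)$, equation (\ref{merge}) shows that the
$f_n$ satisfy the hypothesis of Lemma~\ref{ran}. Hence $f_n=0$.

At any point of $\Conf_n$, let $\alpha_{\ba,i}$ be the cotangent vectors of
Proposition~\ref{forms}(a). We have shown that
$$\sum_{\ba,i}\mu(a_1)\cdots\mu(a_n)\,\alpha_{\ba,i}(\xi_m)^k=0\quad\text{for all $k\ge1$.}$$
The weights are positive, so a Vandermonde determinant shows that every
$\alpha_{\ba,i}(\xi_m)$ is zero. Where no $z_i$ vanishes, $\xi_1,\ldots,\xi_n$ span the
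tangent space. Thus all $s_k(V(\ba;c))$ vanish, and Proposition~\ref{forms}(d) applies.
\end{proof}

\begin{cor}\label{places}
If every Galois conjugate of $\CC$ has property U, then $\CC$ has property F.
\end{cor}

\begin{proof}
By Proposition~\ref{standard}(a) and (d), we may assume that $\CC$ is ribbon and defined over
a number field $E$. The image of $\PB_n$ on $V(\ba;c)$ is a finitely generated subgroup of
some $\GL_N(E)$. Its matrix entries are integral outside a finite set of places. They are
bounded at the remaining finite places by Theorem~\ref{integral}, and at the infinite places
by hypothesis. So there are only finitely many of them.
\end{proof}

\section{The Criterion}

For simple objects $a$ and $b$ of a ribbon fusion category, put
$$U_{a,b}:=V(a,b,b^*,a^*;\one),\qquad v_{a,b}:=\coev_{a\otimes b}\in U_{a,b}.$$
The map
\begin{equation}\label{ident}
\End(a\otimes b)\to U_{a,b},\qquad f\mapsto (f\otimes 1)\,v_{a,b},
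\end{equation}
is an isomorphism. Let $\varepsilon_{a,b}$ be the functional on $U_{a,b}$ corresponding to
$\Tr$. The vector $v_{a,b}$ is a pair of nested cups and $\varepsilon_{a,b}$ is a pair of
nested caps. So for $\beta\in\PB_4$, the number $\varepsilon_{a,b}(\beta v_{a,b})$ is the
invariant of a two-bridge link whose components are colored $a$ and $b$.

\begin{theorem}\label{criterion}
Let $\CC$ be a ribbon fusion category generated by $\G$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\CC$ has property U;
\item[(b)] $\B_3$ has bounded image in $\End(X^{\otimes3})$ for every object $X$;
\item[(c)] for all $a\in\G$ and all $b$, the $\PB_4$-orbit of $v_{a,b}$ is bounded.
\end{enumerate}
If all dimensions in $\CC$ are positive, these are also equivalent to:
\begin{enumerate}
\item[(d)] for all $a\in\G$ and all $b$, the invariants of the two-bridge links with
components colored $a$ and $b$ are bounded.
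\end{enumerate}
Conditions (a) and (b) are equivalent even if $\CC$ is not ribbon.
\end{theorem}

\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Lemma~\ref{reduce}(b). Also (a) implies (d),
since two-bridge links are plat closures of braids on four strands. The last assertion
follows from the others by Proposition~\ref{standard}(a). We must deduce (a) from (c), and
from (d) when the dimensions are positive.

Fix $a\in\G$ and $b$, and drop the subscripts from $U$, $v$ and $\varepsilon$. Let $H$ be the
Hodge grading of $U$. Let $H^{(0)}$ and $H^{(1)}$ be its limits at the bracketings
$$a\bigl((b\,b^*)\,a^*\bigr)\qquad\text{and}\qquad(a\,b)(b^*a^*)$$
respectively. For simple $c$, let $w(c)$ be the eigenvalue of $h_{c,c^*}$ on the line
$V(c,c^*;\one)$.

We first compute $H^{(0)}$ on $v$. In the decomposition of $U$ given by the first bracketing,
$v$ spans the summand in which $b\otimes b^*$ is fused to $\one$, namely
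$$V(b,b^*;\one)\otimes V(\one,a^*;a^*)\otimes V(a,a^*;\one).$$
The functional $\varepsilon$ vanishes on all the other summands. Hence
\begin{equation}\label{pure}
H^{(0)}v=\lambda v,\qquad \varepsilon\circ H^{(0)}=\lambda\varepsilon,\qquad
\lambda=\kappa(a)+w(b),
\end{equation}
where $\kappa(a)$ is a rational number depending only on $a$.

Next we compute $H^{(1)}$. For $e\colon c\to a\otimes b$ and $e'\colon a\otimes b\to c$ we have
$$(ee'\otimes1)\,v=(e\otimes e'^{\,*})\,\coev_c.$$
The three terms of $H^{(1)}$ act on the three factors $e$, $e'^{\,*}$ and $\coev_c$. So, under
(\ref{ident}), $H^{(1)}$ sends $f=ee'$ to
$$h_{a,b}\,f+f\,h'_{a,b}+w(c)f.$$
Let $x\in\End(a\otimes b)$ be the element which acts on each $V(a,b;c)$ as
\begin{equation}\label{xdef}
h_{a,b}+\tfrac12\bigl(\varphi(a)+\varphi(b)-\varphi(c)+w(c)-\lambda\bigr),
\end{equation}
with $\varphi$ as in Lemma~\ref{mirror}. It is diagonalizable with real eigenvalues, and by
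that lemma
\begin{equation}\label{anti}
(H^{(1)}-\lambda)f=xf+fx\quad\text{for all $f\in\End(a\otimes b)$.}
\end{equation}

We claim that $x=0$. Put $\delta=H^{(1)}-H^{(0)}$, and decompose $U$ as in (\ref{isotypic}).
The terms $K_i$ cancel, so $\delta=\bigoplus_i\delta_i\otimes1$ with $\delta_i\in\End(S_i)$.
Moreover $\delta_i=0$ whenever $S_i$ has bounded monodromy.

Suppose (c) holds. If $v$ has a non-zero component in $S_i\otimes W_i$, then some non-zero
vector of $S_i$ has a bounded orbit. This orbit spans $S_i$, so $S_i$ has bounded monodromy.
Thus $\delta v=0$. But $v$ corresponds to $f=1$, so by (\ref{pure}) and (\ref{anti}),
$\delta v$ corresponds to $2x$. Hence $x=0$.

Suppose instead that (d) holds and the dimensions are positive. There are $M_i\in\End(S_i)$
such that
$$\varepsilon\Bigl(\bigl(\textstyle\bigoplus_i g_i\otimes1\bigr)v\Bigr)=\sum_i\tr(g_iM_i)
\quad\text{for all $g_i\in\End(S_i)$.}$$
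The group algebra of $\PB_4$ maps onto $\bigoplus_i\End(S_i)$. So if $M_i\ne0$, every matrix
coefficient of $S_i$ is a finite linear combination of two-sided translates of the bounded
function $\beta\mapsto\varepsilon(\beta v)$, and then $\delta_i=0$. It follows that
$\varepsilon(\delta^2v)=0$. On the other hand, (\ref{pure}) and (\ref{anti}) give
$$\varepsilon(\delta^2v)=\varepsilon\bigl((H^{(1)}-\lambda)^2v\bigr)=4\Tr(x^2)
=4\sum_c d_c\,\tr\bigl(x^2\mid V(a,b;c)\bigr).$$
Again $x=0$, and the claim is proved.

Put $\eta=(\kappa-\varphi)/2$ and $\psi=(w-\varphi)/2$. By (\ref{xdef}), the vanishing of $x$
says that for all $a\in\G$ and all $b$ and $c$,
$$h_{a,b}=\eta(a)+\psi(b)-\psi(c)\quad\text{on $V(a,b;c)$.}$$
Now let $\ba\in\G^n$, and let $t$ be the bracketing $a_1(a_2(\cdots a_n))$. The sum defining
$h_t$ telescopes, and $h_t$ acts on $V(\ba;c)$ as the scalar
$$\eta(a_1)+\cdots+\eta(a_{n-1})+\psi(a_n)-\psi(c).$$
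The Hodge grading of $V(\ba;c)$ has constant eigenvalues and tends to $h_t$, so it has only
one eigenvalue. The flat Hermitian form of (H2) is therefore definite. By
Lemma~\ref{reduce}(a), $\CC$ has property U.
\end{proof}

\begin{theorem}\label{finite}
\begin{enumerate}
\item[(a)] Let $X$ be the direct sum of the simple objects of a braided fusion category
$\CC$. Then $\CC$ has property F if and only if $\B_3$ has finite image in
$\End(X^{\otimes3})$.
\item[(b)] A weakly integral ribbon fusion category has property F if and only if the
invariants of two-bridge links colored by simple objects take only finitely many values.
\end{enumerate}
\end{theorem}

\begin{proof}
Both conditions are clearly necessary, and both are inherited by Galois conjugates. By
Corollary~\ref{places}, it is enough to show that each implies property U.

The condition in (a) shows that $\PB_3$ has finite image on every product of three simple
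objects. This gives condition (b) of Theorem~\ref{criterion}.

In (b), replace the ribbon structure by the positive one of Proposition~\ref{standard}(c).
This multiplies the twists by signs and each $\varepsilon_{a,b}$ by a constant, so the
invariants still take finitely many values. This gives condition (d) of
Theorem~\ref{criterion}.
\end{proof}

\section{Braid Group Images}

We say that $a\otimes b$ is \emph{multiplicity-free} if $\dim V(a,b;c)\le1$ for all $c$. In
this case the criterion can be checked from the dimensions alone. The idea of obtaining
unitarity from positivity of the weights of a Markov trace goes back to Jones and Wenzl;
see \cite{We} for the case of BMW algebras.

\begin{prop}\label{positive}
Let $\CC$ be a ribbon fusion category. Suppose that $a\otimes b$ is multiplicity-free and that
its simple summands have positive dimension. Then $\PB_4$ preserves a positive definite
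Hermitian form on $U_{a,b}$.
\end{prop}

\begin{proof}
Consider framed oriented tangles, colored by simple objects of the center $\M$, from the empty
set to four points labelled $a,b,b^*,a^*$. Let $\mathcal T$ be the vector space with these
tangles as a basis, and let $\Phi\colon\mathcal T\to U_{a,b}$ be the Reshetikhin-Turaev map.
Define a form on $\mathcal T$, antilinear in the first variable, by
$$\langle T,T'\rangle=J(\bar T\circ T').$$
It depends on $T'$ only through $\Phi(T')$. It is Hermitian by Lemma~\ref{linkconj}, so it
descends to the image of $\Phi$. It is invariant under $\PB_4$, because
$\bar\beta=\beta^{-1}$ for every braid $\beta$.

Let $p_c\in\End(a\otimes b)$ be the projection onto the summand $c$, and put
$v_c=(p_c\otimes1)v_{a,b}$. As $a\otimes b$ is multiplicity-free, the $v_c$ form a basis of
$U_{a,b}$. For a simple object $y$ of $\M$, let $T_y$ be the tangle formed by the two nested
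cups and a horizontal circle, colored $y$, around the strands $a$ and $b$. In $\bar T_y$ the
orientation of the circle is reversed. Hence, summing over the summands $c$ of $a\otimes b$,
$$\Phi(T_y)=\sum_c\chi_c(y)\,v_c,\qquad
\langle T_y,T_{y'}\rangle=\sum_c\overline{\chi_c(y)}\,\chi_c(y')\,d_c.$$
The functions $\chi_c$ are linearly independent. So $\Phi$ is surjective, and the $v_c$ are
orthogonal with $\langle v_c,v_c\rangle=d_c>0$.
\end{proof}

We now have our main result.

\begin{theorem}\label{main}
Let $\CC$ be a braided fusion category generated by a set $\G$ of simple objects, and suppose
that $a\otimes b$ is multiplicity-free for all $a\in\G$ and all simple $b$.
\begin{enumerate}
\item[(a)] If $\CC$ is pseudo-unitary, all of its braid group representations are unitarizable.
\item[(b)] If $\CC$ is weakly integral, it has property F.
\item[(c)] If $\CC$ is modular or pseudo-unitary, it has property F if and only if it is weakly
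integral.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), give $\CC$ its positive ribbon structure. By Proposition~\ref{positive}, condition (c)
of Theorem~\ref{criterion} holds.

For (b), note that the Galois conjugates of $\CC$ have the same fusion rules as $\CC$. They are
therefore weakly integral, hence pseudo-unitary, and they satisfy the hypothesis on $\G$. By (a)
they all have property U, and Corollary~\ref{places} applies.

Part (c) follows from (b) and \cite[Theorem 1.1]{LiR}, according to which a modular or
pseudo-unitary braided fusion category with property F is weakly integral.
\end{proof}

In terms of a single tower of algebras, part (b) reads as follows.

\begin{cor}
Let $a$ be a simple object of a braided fusion category. Suppose that the Bratteli diagram of
the tower $\End(a^{\otimes n})$ has no multiple edges and that $\FPdim(a)^2\in\Z$. Then $\B_n$
has finite image in $\End(a^{\otimes n})$ for every $n$.
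\end{cor}

\begin{proof}
The summands $b$ of the powers of $a$ are the simple objects of a fusion subcategory, and each
$a\otimes b$ is multiplicity-free. It remains to see that this subcategory is weakly integral.
A Frobenius-Perron dimension is an algebraic integer at least as large as the absolute value of
each of its conjugates. So every summand of an object of integral Frobenius-Perron dimension
again has integral Frobenius-Perron dimension. Applying this to
$b\otimes b^*\subset a^{\otimes n}\otimes (a^*)^{\otimes n}$ gives $\FPdim(b)^2\in\Z$.
\end{proof}

\begin{remark}
The Temperley-Lieb, Hecke and BMW towers have no multiple edges. The finiteness of the images at
$\ell=6$ in \cite{LR} is the case $\FPdim(a)=3$ of the corollary. The corollary does not
identify the finite groups, but it needs no presentation of the algebras and no formula for the
braiding.
\end{remark}

Multiplicity-freeness was used at only one point, to show that the vectors $v_c$ span $U_{a,b}$.
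For an arbitrary pseudo-unitary category, the proof of Proposition~\ref{positive} shows that the
form on tangles is positive definite on the center of $\End(a\otimes b)$. We do not know whether
it is positive on the span of the $\PB_4$-orbit of $v_{a,b}$. If it is, then the Cauchy-Schwarz
inequality bounds the invariant of every two-bridge link colored $a$ and $b$ by $d_ad_b$. By
Theorem~\ref{criterion} and Corollary~\ref{places}, such a bound would show that every weakly
integral braided fusion category has property F.

\end{document}
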